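\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\area}{\operatorname{area}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Cantori and the devil's staircase]{Hyperbolicity of cantori and completeness of the devil's staircase for typical twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper concerns the action-minimizing orbits of area-preserving twist maps, with no assumption that the nonlinearity is small or large. We prove Aubry's conjecture that the rotation number is a complete devil's staircase when the hull functions increase by jumps only, and we give a necessary and sufficient condition for completeness. After adding a typical, arbitrarily small analytic potential to any given map, more is true. For almost every rotation number, the Aubry--Mather set is either an invariant circle or a uniformly hyperbolic Cantor set. The cantori have zero total area, and the staircase is complete wherever there are no invariant circles.
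\end{abstract}

\maketitle

\section{Introduction}

Most of what is known about twist maps in terms of Lebesgue measure comes from two opposite regimes. Near an integrable map, invariant circles fill most of the phase space. When the nonlinearity is very strong, the circles are replaced by invariant Cantor sets \cite{ALD,M82}, called cantori, which are then uniformly hyperbolic \cite{Go} and of dimension zero \cite{Mk}. Aubry--Mather theory supplies a circle or a cantorus for every irrational rotation number in every regime, but it says little about their size or stability.

The following questions about the intermediate range date from the 1980s. Is a cantorus normally hyperbolic? Can the cantori together fill a set of positive area? When the cohomology class is varied, is the rotation number locked at rational values almost everywhere, so that its graph is a \emph{complete} devil's staircase? Aubry \cite{Au} conjectured completeness when the hull functions, which parametrize the cantori, increase by jumps only. A stronger form of the conjecture assumes only that there are no invariant circles. It is the counterpart of the picture of MacKay, Meiss and Percival \cite{MMP}, in which resonances then fill the phase space.

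We prove the first form of the conjecture for all twist maps. For typical twist maps we prove the second form, and we answer the other two questions.

The guiding idea is taken from the work of Tanzi and Young \cite{TY} on excitation-inhibition networks. To show that little mass lies in an unfavorable region, they follow a monotone curve, prove that it is steep whenever it is in that region, and compare this slope with the total range of its lift. We make this comparison in parameter space, twice. Varying the cohomology class gives a monotone function whose slope dominates the mass of an arc under the minimizing measure. Varying the potential gives a monotone function which cannot have finite slope at a nonhyperbolic cantorus. The reason is that a cantorus misses an arc, so a periodic potential can push all of its points in the same direction.

The results differ from earlier ones in two respects. First, hyperbolicity is not a hypothesis. To our knowledge, completeness was previously available only under hyperbolicity assumptions or in solvable models; see \cite{Au,Mk,SX}. Second, the conclusions hold for almost every rotation number, and the perturbations may be analytic. Le Calvez \cite{LC} obtained hyperbolicity for generic maps on an open dense set of rotation numbers, made of small neighborhoods of the rationals. The theorem of \cite{CFR} fixes the cohomology class and perturbs in the $C^2$ topology.

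Several tools are borrowed. The ordering of weak KAM solutions is in \cite{AZ}, and Lemma \ref{slope} is a one-sided analogue of a formula in \cite{AZ2} for maps with an invariant foliation. The $L^2$ estimate in Sect.~\ref{densities} is of a type introduced by Evans and Gomes \cite{EG}. Concavity of the minimal action in the potential is used for generic uniqueness in \cite{Mn}, and second derivatives of concave functions are used for randomly kicked systems in \cite{KZ}.

Two things are not proved here. The strong form of the conjecture remains open for individual maps, the standard map among them. Nor do we show that the invariant circles in our theorems are smooth.

\section{Description of the model}

Sect.~\ref{overview} is informal. Definitions and the classical facts that we use are in Sect.~\ref{precise}, and the standing assumptions are in Sect.~\ref{assumptions}.

\subsection{Overview}\label{overview}
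An orbit of a twist map can be read as an equilibrium of a chain of atoms on a periodic substrate. Pulling the chain with tension $c$ selects a ground state with mean spacing $\rho(c)$. If this spacing is irrational, the positions of the atoms modulo $1$ fill out either the circle or a Cantor set. A rational spacing may persist over an interval of tensions, and these intervals are the steps of the staircase. A typical system is obtained by adding a small random periodic potential to the substrate.

\subsection{Precise description}\label{precise}
Let $\T=\R/\Z$, and write $|E|$ for the Lebesgue measure of a subset of $\R$ or $\T$. For the facts in Paragraphs A--C, see \cite{Ba,M90,MF}.

\medskip\noindent
A. \emph{The map.} Let $h:\R^2\to\R$ be $C^2$, with $h(x+1,y+1)=h(x,y)$. Subscripts $1,2$ denote partial derivatives. The twist map of $\T\times\R$ generated by $h$ is
\[
f\big(x,-h_1(x,y)\big)=\big(y,h_2(x,y)\big).
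\]
A sequence $(x_k)_{k\in\Z}$ is \emph{minimal} if no change of finitely many terms lowers $\sum_k h(x_k,x_{k+1})$. The points $(x_k,-h_1(x_k,x_{k+1}))$ then form an orbit.

\medskip\noindent
B. \emph{Circles and cantori.} For irrational $\omega$ there is a strictly increasing, right-continuous \emph{hull function} $u=u_\omega$, with $u(\theta+1)=u(\theta)+1$, such that
\begin{equation}\label{ground}
\big(u(\theta+k\omega+0)\big)_k\quad\text{and}\quad\big(u(\theta+k\omega-0)\big)_k,\qquad\theta\in\R,
\end{equation}
are the recurrent minimal sequences of rotation number $\omega$. It is unique up to translation of $\theta$. These orbits form the \emph{Aubry--Mather set} $M_\omega$, a Lipschitz graph over a compact set $P_\omega\subset\T$.

If $u$ is continuous, $M_\omega$ is an invariant circle on which $f$ is conjugate to a rotation. Otherwise $M_\omega$ is a \emph{cantorus}. The gaps of $P_\omega$ then correspond to the jumps of $u$, which come in orbits $\theta+\Z\omega$.

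Let $\mu_\omega$ be the distribution of $(u(\theta),u(\theta+\omega))$ in $\R^2/\Z(1,1)$, for $\theta$ uniform in $[0,1]$. Both of its marginals on $\T$ equal a nonatomic measure $\nu_\omega$ with support $P_\omega$. These measures are weakly continuous in $\omega\notin\Q$.

\medskip\noindent
C. \emph{The staircase.} Call $v:\R\to\R$ \emph{admissible} if $v(\theta)-\theta$ is measurable, bounded and $1$-periodic, and put
\[
\A_\omega(v)=\int_0^1h\big(v(\theta),v(\theta+\omega)\big)\,d\theta .
\]
The function $\beta(\omega)=\A_\omega(u_\omega)$ extends to a strictly convex, superlinear function on $\R$ that is differentiable at each irrational. Its Legendre transform $\alpha$ is $C^1$. The \emph{staircase} $\rho=\alpha'$ is continuous and nondecreasing, and it takes each irrational value exactly once. Let
\[
Z=\{c:\rho(c)\notin\Q\}.
\]
For $c\in Z$, we shorten $M_{\rho(c)},P_{\rho(c)},\mu_{\rho(c)},\nu_{\rho(c)}$ to $M_c,P_c,\mu_c,\nu_c$.

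\medskip\noindent
D. \emph{Typical maps.} List the functions $\cos2\pi nx$, $\sin2\pi nx$, $n\ge1$, as $e_1,e_2,\dots$. Fix any $r_j>0$ with $\sum r_j\|e_j\|_{C^3}<\infty$. Let $\PP$ be the law of $V=\sum a_je_j$, where the $a_j$ are independent and uniform in $[-r_j,r_j]$, and set
\[
h_V(x,y)=h(x,y)+V(x).
\]
The $r_j$ may be as small as desired. A property that holds almost surely for every such $\PP$ is therefore obtained by arbitrarily small analytic perturbations.

\subsection{Technical assumptions}\label{assumptions}
There are constants $b,B>0$ such that
\begin{itemize}
\item[(A1)] $h_{12}\le-b$;
\item[(A2)] $|h_{11}|,\,|h_{12}|,\,|h_{22}|\le B$;
\item[(A3)] the second derivatives of $h$ are locally H\"older continuous.
\end{itemize}
Assumption (A3) is used only in Sect.~\ref{UH}. Each $h_V$ satisfies the same assumptions, with a larger $B$.

\section{The main results and an example}

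\subsection{Main results}

\begin{definition}
The staircase is \textbf{complete} over an interval $J$ if $\rho^{-1}(J\setminus\Q)$ has Lebesgue measure zero.
\end{definition}

\begin{theorem}\label{typical}
For $\PP$-a.e.\ $V$, the twist map generated by $h_V$ has the following properties.
\begin{itemize}
\item[(a)] The union of all its cantori has zero area.
\item[(b)] For a.e.\ $c$, either $\rho(c)$ is rational, or $M_c$ is an invariant circle and $\nu_c$ has a density in $L^3$.
\item[(c)] The staircase is complete over an interval $J$ if and only if those $M_\omega$, $\omega\in J\setminus\Q$, that are circles have zero total area. In particular, it is complete if there are no such circles.
\end{itemize}
\end{theorem}

This is deduced from two independent results. The first puts no arithmetic condition on the rotation number.

\begin{theorem}\label{dichotomy}
Let $\omega$ be irrational. For $\PP$-a.e.\ $V$, the set $M_\omega$ of $h_V$ is either an invariant circle or a cantorus with the following properties:
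\begin{itemize}
\item[(i)] it is uniformly hyperbolic;
\item[(ii)] its gaps form a single orbit;
\item[(iii)] it has Hausdorff dimension zero.
\end{itemize}
Moreover, for $\PP$-a.e.\ $V$ this alternative holds for a.e.\ $\omega$.
\end{theorem}

The second involves no perturbation.

\begin{theorem}\label{all}
Let $h$ be any generating function satisfying (A1) and (A2).
\begin{itemize}
\item[(a)] For a.e.\ $c\in Z$, the measure $\nu_c$ has a density $\phi_c$, and $\int_\T\phi_c^3\le8B\rho'(c)$.
\item[(b)] For every Borel set $\Omega$ of irrationals,
\[
\area\Big(\bigcup_{\omega\in\Omega}M_\omega\Big)=|\rho^{-1}(\Omega)|\le8B|\Omega| .
\]
\item[(c)] The staircase is complete over $J$ if and only if the irrationals $\omega\in J$ for which $\nu_\omega$ has a density in $L^3$ form a null set.
\end{itemize}
\end{theorem}

If $u_\omega$ increases by jumps only, then $|P_\omega|=0$ and $\nu_\omega$ is singular. Thus (c) contains Aubry's conjecture, and his hypothesis is needed only for almost every $\omega$. Part (b) shows, for instance, that the Aubry--Mather sets with Liouville rotation numbers always have zero total area.

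\subsection{The Frenkel--Kontorova chain}
Take
\[
h(x,y)=\tfrac12(y-x)^2+\frac{k}{4\pi^2}\cos2\pi x,
\]
which generates the standard map. For $k>4/3$ it has no homotopically nontrivial invariant circle \cite{M84}. This persists when a $C^2$-small potential is added, because such circles are uniformly Lipschitz graphs and the map commutes with the unit vertical translation. Hence, for every $k>4/3$ and almost every sufficiently small $V$, the whole staircase is complete and almost every cantorus is uniformly hyperbolic.

The exceptional set in Theorem \ref{dichotomy} cannot be removed. If the potential has period $\frac12$, then $u(\theta+\frac12)=u(\theta)+\frac12$, so every cantorus has at least two orbits of gaps. See \cite{BM} for more on such cantori.

\section{Distribution of minimizing mass: a first estimate}\label{mass}

In Sects.~\ref{mass} and \ref{general}, only (A1) and (A2) are assumed. An individual measure $\nu_c$ may be very singular. The purpose of this section is to show that averaging over $c\in Z$ always produces a density, and to bound that density.

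\subsection{Setup and main proposition}
By the weak KAM theorem (see \cite{CG,AZ}), for each $c$ there is a continuous $U_c:\R\to\R$ with
\begin{equation}\label{wkam}
U_c(x+1)=U_c(x)+c,\qquad U_c(y)=\min_x\big[U_c(x)+h(x,y)\big]+\alpha(c).
\end{equation}
Fix one for each $c$. Let $\Phi_c(y)$ be the smallest $x$ at which the minimum is attained, and let
\[
\Delta_c(x,y)=U_c(x)+h(x,y)+\alpha(c)-U_c(y)\ \ge0 .
\]
For admissible $v$, the function $U_c(v(\theta))-c\theta$ is periodic, so
\[
\int_0^1\Delta_c\big(v(\theta),v(\theta+\omega)\big)\,d\theta=\A_\omega(v)+\alpha(c)-c\omega .
\]
Taking $c=\beta'(\omega)$ gives the variational principle
\begin{equation}\label{percival}
\beta(\omega)=\min\{\A_\omega(v):v\text{ admissible}\},\qquad\omega\notin\Q .
\end{equation}
Taking $\omega=\rho(e)$ and $v=u_\omega$ gives, for $e\in Z$ and any $c$,
\begin{equation}\label{defect}
\int\Delta_c\,d\mu_e=\alpha(c)-\alpha(e)-\rho(e)(c-e)\le(c-e)\big(\rho(c)-\rho(e)\big).
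\end{equation}

\begin{proposition}\label{massbound}
For $c_1<c_2$ in $Z$, we have, as measures on $\T$,
\[
\int_{Z\cap[c_1,c_2]}\nu_c\,dc\ \le\ (U_{c_2}'-U_{c_1}')\,dx .
\]
\end{proposition}

\subsection{Geometry of the solutions}
The next lemma is standard. A proof is included in the Appendix.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(i)] $U_c(y)-\frac B2y^2$ is concave. If $U_c$ is differentiable at $y$, then $\Phi_c(y)$ is the only minimizer in \eqref{wkam}, and $U_c'(y)=h_2(\Phi_c(y),y)$.
\item[(ii)] If $\Delta_c(x,y)=0$ and $p=-h_1(x,y)$, then for all $s$,
\[
|U_c(s)-U_c(x)-p(s-x)|\le\tfrac B2(s-x)^2 .
\]
\item[(iii)] $\Phi_c(y+1)=\Phi_c(y)+1$, and $\Phi_c(y')-\Phi_c(y)\ge\frac b{2B}(y'-y)$ for $y<y'$. The rotation number of $\Phi_c$ is $-\rho(c)$.
\item[(iv)] If $U_c$ is differentiable at $x$, then $\big(U_c'(x)+h_1(x,y)\big)^2\le4B\Delta_c(x,y)$ for all $y$.
\item[(v)] Let $c\in Z$, $\omega=\rho(c)$ and $u=u_\omega$. Then $\Delta_c$ vanishes on consecutive terms of the sequences \eqref{ground}, $U_c$ is differentiable on $P_c$, the set $M_c$ lies in the graph of $U_c'$, and $\Phi_c(u(\theta\pm0))=u(\theta-\omega\pm0)$.
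\end{itemize}
\end{lemma}

Given $c$ and $c'$, write $D=U_{c'}-U_c$. Using the minimizer for one parameter as a competitor for the other gives
\begin{equation}\label{twosided}
D(\Phi_{c'}y)\le D(y)-\alpha(c')+\alpha(c)\le D(\Phi_cy).
\end{equation}
Consequently
\begin{equation}\label{transport}
D(y)-D(x)\ge D(\Phi_{c'}^ny)-D(\Phi_c^nx)\qquad\text{for all }x,y\text{ and }n\ge0 .
\end{equation}

\begin{lemma}\label{order}
If $\rho(c)<\rho(c')$, then $D$ is nondecreasing.
\end{lemma}

\begin{proof}
Let $x<y$. By Lemma \ref{basic}(iii), $\Phi_{c'}^ny-\Phi_c^nx\to-\infty$. In view of \eqref{transport}, we may replace $x,y$ by their last iterates before the order is first lost. So assume that $y^*=\Phi_{c'}y$ and $x^*=\Phi_cx$ satisfy $y^*\le x^*$. Then
\begin{align*}
U_{c'}(x)&\le U_{c'}(y)+h(y^*,x)-h(y^*,y),\\
U_c(y)&\le U_c(x)+h(x^*,y)-h(x^*,x).
\end{align*}
Adding these gives $D(x)-D(y)\le\int_{y^*}^{x^*}\!\int_x^yh_{12}(s,t)\,dt\,ds\le0$.
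\end{proof}

We come to the slope estimate. Here $\nu_c$ is lifted periodically to $\R$.

\begin{lemma}\label{slope}
For every $c\in Z$ and $a<a'$,
\[
\liminf_{c'\downarrow c}\frac{D(a')-D(a)}{c'-c}\ge\nu_c([a,a']).
\]
\end{lemma}

\begin{proof}
Put $\delta=c'-c$, $\omega=\rho(c)$ and $u=u_\omega$. Since $c\in Z$, we have $\rho(c')>\omega$. So $D$ is nondecreasing, and $D(x+1)=D(x)+\delta$. In particular $|D(x)-D(0)|\le\delta(|x|+1)$.

By (A1), $h(x,y)$ grows quadratically in $|y-x|$. Thus, as $c'\downarrow c$ and $y'\to y$, the points $\Phi_{c'}(y')$ stay bounded, and their limits minimize $U_c+h(\cdot,y)$. For $y=u(\theta)$ this minimizer is unique, by Lemma \ref{basic}(i),(v). Induction gives
\[
\Phi_{c'}^n(u(\theta))\to u(\theta-n\omega)\qquad\text{as }c'\downarrow c .
\]

The set $\{\theta:a\le u(\theta)\le a'\}$ is an interval of length $\nu_c([a,a'])$, which we may assume positive. Choose $\theta_1<\theta_2<\theta_3$ in it, and fix $N$. For small $\delta$ we have $\Phi_{c'}^n(u(\theta_3))\ge u(\theta_2-n\omega)$ for all $n<N$. By \eqref{transport},
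\[
D(a')-D(a)\ge D(u(\theta_2-n\omega))-D(u(\theta_1-n\omega)),\qquad 0\le n<N .
\]
Write $D(u(\theta))=\delta(\theta+\psi(\theta))$. The function $\psi$ depends on $c'$, but it is periodic with variation at most $2$. By Koksma's inequality, its average along any orbit segment of length $N$ of the rotation by $\omega$ is within $\varepsilon_N$ of $\int_0^1\psi$, where $\varepsilon_N\to0$ depends only on $\omega$ and $N$. Averaging over $n<N$ gives
\[
D(a')-D(a)\ge\delta(\theta_2-\theta_1-2\varepsilon_N).
\]
Let $\delta\to0$, then $N\to\infty$, and finally $\theta_2-\theta_1\to\nu_c([a,a'])$.
\end{proof}

\subsection{Proof of the mass bound}

\begin{proof}[Proof of Proposition \ref{massbound}]
Fix $a<a'$. By Lemma \ref{order}, the function $G(c)=U_c(a')-U_c(a)$ is nondecreasing on $Z\cap[c_1,c_2]$. Extend it from this set to a nondecreasing function on $[c_1,c_2]$. Every point of $Z$ is a limit of larger points of $Z$. So Lemma \ref{slope} gives $G'(c)\ge\nu_c([a,a'])$ at each $c\in Z\cap(c_1,c_2)$ where $G$ is differentiable. The integral of the slope of a monotone function is at most its range. Therefore
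\[
\int_{Z\cap[c_1,c_2]}\nu_c([a,a'])\,dc\le G(c_2)-G(c_1)=\int_a^{a'}(U_{c_2}'-U_{c_1}')\,dx .\qedhere
\]
\end{proof}

\section{The staircase of an arbitrary twist map}\label{general}

The three parts of Theorem \ref{all} are proved in turn.

\subsection{Existence of densities}\label{densities}
Let $c\in Z$ be a density point of $Z$ at which $\rho$ has a finite derivative. Almost every $c\in Z$ is of this kind. Take $c'=c+\delta\in Z$ with $\delta>0$, and put
\[
\bar\nu=\frac1\delta\int_{Z\cap[c,c']}\nu_e\,de .
\]
By Proposition \ref{massbound}, $\bar\nu=w\,dx$ with $0\le w\le D'/\delta$.

Outside a countable set of $x$, Lemma \ref{basic}(iv) gives
\[
D'(x)^2\le8B(\Delta_c+\Delta_{c'})(x,y)\quad\text{for all }y.
\]
Integrate against $\mu_e$, for $e\in Z\cap[c,c']$. Since $\nu_e$ has no atoms, \eqref{defect} yields
\[
\int(D')^2\,d\nu_e\le8B\,\delta\,\big(\rho(c')-\rho(c)\big).
\]
It follows that
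\[
\int w^3\,dx\le\frac1{\delta^2}\int(D')^2\,d\bar\nu\le8B\,\frac{\rho(c')-\rho(c)}{\delta}.
\]
As $\delta\to0$, $\bar\nu$ converges weakly to $\nu_c$, by continuity of $e\mapsto\nu_e$ and the choice of $c$. Weak compactness in $L^3$ now gives Theorem \ref{all}(a).

\subsection{Areas}
Since $\int\phi_c^3\ge1$, part (a) implies $\rho'\ge1/(8B)$ a.e.\ on $Z$. For any open interval $O$, therefore,
\[
|Z\cap\rho^{-1}(O)|\le8B\int_{\rho^{-1}(O)}\rho'\le8B|O| .
\]
Covering $\Omega$ by intervals proves the inequality in (b).

Let $E=\rho^{-1}(\Omega)$ and $M_E=\bigcup_{c\in E}M_c$. This set is measurable, as the projection of a Borel set. If $c_1<c<c_2$ and $c\in Z$, then $\rho(c_1)<\rho(c)<\rho(c_2)$. By Lemmas \ref{basic}(v) and \ref{order}, every $(x,p)\in M_c$ satisfies $U_{c_1}'(x)\le p\le U_{c_2}'(x)$ whenever these two derivatives exist. The region so defined has area $c_2-c_1$. Covering $E$ by intervals gives $\area(M_E)\le|E|$.

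For the opposite inequality, let $m_c$ be the lift of $\nu_c$ to $M_c$, and let $\sigma=\int_Zm_c\,dc$. Consider a rectangle $R=[a,a+r]\times[p_1,p_2]$ with $r<1$. If $M_c$ meets $R$, Lemma \ref{basic}(ii) gives
\[
rp_1-\tfrac B2r^2\le U_c(a+r)-U_c(a)\le rp_2+\tfrac B2r^2 .
\]
Apply Proposition \ref{massbound}, with $c_1$ and $c_2$ tending to the infimum and supremum of such $c$. We obtain $\sigma(R)\le\area(R)+Br^2$. Cutting $R$ into many vertical strips removes the error term. Thus $\sigma\le\area$, and $|E|\le\sigma(M_E)\le\area(M_E)$. This proves (b).

\subsection{The criterion for completeness}
If the set of rotation numbers described in (c) is null, the staircase is complete over $J$ by (a) and (b). The converse comes from the next lemma.

\begin{lemma}\label{lipschitz}
There is $C=C(b,B)$ such that, if $c<c'$ are in $Z$ and $\nu_c,\nu_{c'}$ have densities $\phi,\tilde\phi\in L^3$, then
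\[
\rho(c')-\rho(c)\le C\|\phi\|_3^2\,\|\tilde\phi\|_3\,(c'-c).
\]
\end{lemma}

\begin{proof}
Put $\omega=\rho(c)$ and $\omega'=\rho(c')$. Let $\Theta$ be the continuous nondecreasing inverse of $u_\omega$, so that $\Theta'=\phi$. Lemma \ref{basic}(iii),(v) give $\Theta\circ\Phi_c=\Theta-\omega$.

For each $x$, let $t_x$ be the point where $\Phi_c-x$ changes sign. Then $\Theta(t_x)=\Theta(x)+\omega$. For a.e.\ $t$,
\[
\partial_t\Delta_c(x,t)=h_2(x,t)-h_2(\Phi_c(t),t).
\]
By (A1) and Lemma \ref{basic}(iii), this has the sign of $t-t_x$ and modulus at least $\frac{b^2}{2B}|t-t_x|$. Hence $\Delta_c(x,y)\ge\frac{b^2}{4B}(y-t_x)^2$.

Let $\phi^*$ be the Hardy--Littlewood maximal function of $\phi$. As $\Theta-\mathrm{id}$ is periodic,
\[
\omega'-\omega=\int\big(\Theta(y)-\Theta(t_x)\big)\,d\mu_{c'}\le\int\phi^*(y)\,|y-t_x|\,d\mu_{c'} .
\]
The Cauchy--Schwarz inequality and \eqref{defect} give
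\[
(\omega'-\omega)^2\le\frac{4B}{b^2}\,(c'-c)(\omega'-\omega)\int(\phi^*)^2\tilde\phi\,dx .
\]
H\"older's inequality and the maximal theorem in $L^3$ finish the proof.
\end{proof}

Thus $\rho$ is Lipschitz on each of the sets $\{c\in Z:\nu_c\text{ has a density of }L^3\text{ norm}\le n\}$. If the staircase is complete over $J$, these sets meet $\rho^{-1}(J)$ in null sets, and the images of these null sets under $\rho$ are null. This completes the proof of Theorem \ref{all}.

\section{Proof of hyperbolicity and completeness}

We first show that a typical ground state responds at a finite rate to a change of potential (Sect.~\ref{response}). From this property alone we deduce that the gaps of a cantorus shrink rapidly (Sect.~\ref{gaps}), and then that it is uniformly hyperbolic (Sect.~\ref{UH}). Theorem \ref{typical} follows in Sect.~\ref{end}.

\subsection{Response to a change of potential}\label{response}
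Let $\beta_V$ be the function $\beta$ of $h_V$. Let $\mathcal W$ be the countable set of finite rational linear combinations of the $e_j$. Call $(V,\omega)$ \emph{regular} if $\omega$ is irrational and for each $W\in\mathcal W$ there is $K>0$ with
\begin{equation}\label{regular}
\beta_{V+\tau W}(\omega)+\beta_{V-\tau W}(\omega)-2\beta_V(\omega)\ge-K\tau^2\qquad\text{for all }\tau\in\R .
\end{equation}

\begin{lemma}\label{ae}
The regular pairs form a Borel set. For each irrational $\omega$, the pair $(V,\omega)$ is regular for $\PP$-a.e.\ $V$.
\end{lemma}

\begin{proof}
By \eqref{percival}, $\beta_V(\omega)$ is concave in $V$ and $1$-Lipschitz for the supremum norm. It is also continuous in $\omega$, which gives the first assertion.

The right derivative of $s\mapsto\beta_{V+sW}(\omega)$ is monotone with bounded range, so it has a finite slope at a.e.\ $s$. Integrating shows that \eqref{regular} holds at $V+sW$, with some $K$, for each such $s$. Now suppose $W\ne0$ is a combination of $e_1,\dots,e_n$, and fix the $a_j$ with $j>n$. The set of $(a_1,\dots,a_n)$ for which no $K$ works meets each line parallel to $W$ in a null set. By Fubini's theorem it is null.
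\end{proof}

Until the end of Sect.~\ref{UH}, $(V,\omega)$ is a fixed regular pair for which $M_\omega$ is a cantorus. We write $h$ for $h_V$, $u$ for $u_\omega$, and $\A$ for $\A_\omega$. After a translation, $u$ has a jump at $0$. Let $\Gamma\subset\T$ be the gap $(u(0-0),u(0))$.

There is a smooth periodic function with derivative at least $2$ outside $\Gamma$. Approximating it in $C^1$, we find $W\in\mathcal W$ with
\begin{equation}\label{push}
W'\ge1\quad\text{on }\T\setminus\Gamma .
\end{equation}
Fix this $W$ and its constant $K$. In \eqref{percival}, test $\beta_{V+\tau W}$ with an admissible $v$, and test $\beta_{V-\tau W}$ with $u$. Then \eqref{regular} gives
\[
K\tau^2+\tau\int_0^1\big(W(v)-W(u)\big)\,d\theta+\A(v)-\A(u)\ge0\qquad\text{for all }\tau .
\]
Therefore, for every admissible $v$,
\begin{equation}\label{key}
\Big(\int_0^1\big(W(v)-W(u)\big)\,d\theta\Big)^2\le4K\big(\A(v)-\A(u)\big).
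\end{equation}

Below, $q$ is a large denominator of a continued fraction convergent of $\omega$, so that
\begin{equation}\label{separation}
\operatorname{dist}(k\omega,\Z)>\frac1{2q}\qquad\text{for }0<|k|<q .
\end{equation}
We put $N=2\lfloor q/10\rfloor$.

\subsection{Decay of the gaps}\label{gaps}
Let $\lambda$ be the Stieltjes measure $du$, a probability measure on $\T$. Then $\ell_k=\lambda(\{k\omega\})$ is the length of the $k$-th iterate of $\Gamma$. Put
\[
T_n=1-\sum_{|k|\le n}\ell_k .
\]

\begin{proposition}\label{decay}
There is $\kappa>0$ such that $T_N\le e^{-\kappa\sqrt q}$ for all large $q$.
\end{proposition}

\begin{proof}
Let $\eta=1/(4q)$. For $|k|<q/2$, define
\[
I_k^-=(k\omega-\eta,k\omega],\qquad I_k^+=[k\omega,k\omega+\eta),\qquad H_k=\lambda(I_k^-\cup I_k^+).
\]
By \eqref{separation}, the arcs $I_k^-\cup I_k^+$ are pairwise disjoint. For $0\le n\le N$, let
\[
T_n^\pm=1-\sum_{|k|\le n}\lambda(I_k^\pm),\qquad S_n=T_n^-+T_n^+ .
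\]
Since $\lambda(I_k^-)+\lambda(I_k^+)=H_k+\ell_k$ and $\sum H_k\le1$, we have $T_n\le S_n$.

Fix $1\le n<N$. We apply \eqref{key} to a function that carries orbits across the gap. Let $v$ be the admissible function equal to $u(k\omega)$ on $I_k^-$ for $|k|\le n$, and equal to $u$ off the integer translates of these intervals. For $\theta\in(-\eta,0)$, write $x_k=u(\theta+k\omega)$ and $y_k=u(k\omega)$. Both sequences are minimal, and $0\le y_k-x_k\le H_k$ for $|k|\le n+1$.

\smallskip
\emph{The right side of \eqref{key}.} Let $\mathcal E(\theta)$ be the change in the action of $x$ when $x_k$ is replaced by $y_k$ for $|k|\le n$. Let $\mathcal E'(\theta)$ be the change in the action of $y$ under the opposite replacement. By minimality, $\mathcal E'\ge0$. In the sum $\mathcal E+\mathcal E'$, only the two boundary bonds $(k,k+1)$ with $k=n$ and $k=-n-1$ contribute. Each contributes
\[
h(x_k,y_{k+1})+h(y_k,x_{k+1})-h(x_k,x_{k+1})-h(y_k,y_{k+1})\le BH_kH_{k+1}.
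\]
Hence
\[
\A(v)-\A(u)=\int_{-\eta}^0\mathcal E(\theta)\,d\theta\le\eta B\,(H_nH_{n+1}+H_{-n}H_{-n-1}).
\]

\smallskip
\emph{The left side of \eqref{key}.} The arcs $(x_k,y_k)$, $|k|\le n$, are disjoint in $\T$. Their union $Y$ contains $\Gamma$, and $|\T\setminus Y|\ge T_n^-$. Since $\int_\T W'=0$, \eqref{push} gives
\[
\sum_{|k|\le n}\big(W(y_k)-W(x_k)\big)=-\int_{\T\setminus Y}W'\le-T_n^- .
\]
Integrating over $\theta$ shows that the left side of \eqref{key} is at least $(\eta T_n^-)^2$.

\smallskip
Together, these estimates give
\[
T_n^-\le2\sqrt{KBq}\,(H_n+H_{n+1}+H_{-n}+H_{-n-1})\le2\sqrt{KBq}\,(S_{n-1}-S_{n+1}).
\]
The same bound holds for $T_n^+$, by taking $v=u(k\omega-0)$ on $I_k^+$. As $S_{n+1}\le S_n$, we conclude that
\[
S_{n+1}\le\Big(1+\frac1{4\sqrt{KBq}}\Big)^{-1}S_{n-1}.
\]
Iterating $N/2$ times from $S_0\le2$ proves the proposition.
\end{proof}

In particular $\sum_k\ell_k=1$, so $u$ has no jumps outside the orbit of $0$. Also, $P_\omega$ is covered by $2N+1$ arcs of length at most $e^{-\kappa\sqrt q}$, for arbitrarily large $q$. It therefore has Hausdorff dimension zero, and so does the Lipschitz graph $M_\omega$. These are properties (ii) and (iii) of Theorem \ref{dichotomy}.

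\subsection{Uniform hyperbolicity}\label{UH}
For a sequence $x$ as in \eqref{ground} and a finitely supported sequence $\zeta$, the second variation of the action is
\[
Q_x(\zeta)=\sum_kd_k\zeta_k^2-2\sum_kb_k\zeta_k\zeta_{k+1},
\]
where $d_k=h_{22}(x_{k-1},x_k)+h_{11}(x_k,x_{k+1})$ and $b_k=-h_{12}(x_k,x_{k+1})\in[b,B]$.

We use the criterion of Aubry, MacKay and Baesens \cite{AMB}: a compact invariant set of a twist map is uniformly hyperbolic if and only if the second variations along its orbits are invertible on $\ell^2(\Z)$, with uniformly bounded inverses. It is thus enough to find $\varepsilon>0$ such that $Q_x(\zeta)\ge\varepsilon\|\zeta\|_2^2$ for all $x$ and $\zeta$.

\begin{lemma}\label{window}
For large $q$, every $x$ as in \eqref{ground}, and every $\zeta$ supported on $2N+1$ consecutive sites,
\[
Q_x(\zeta)\ge\frac{\|\zeta\|_2^2}{5Kq}.
\]
\end{lemma}

\begin{proof}
The family \eqref{ground} is shift invariant, and $Q_x(\zeta)\ge Q_x(|\zeta|)$. We may therefore assume that $\zeta\ge0$ and that it is supported in $|k|\le N$. Write $x(\theta)=(u(\theta+k\omega))_k$.

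Remove from $\R$ the points $j\omega+\Z$ with $|j|\le2N+1$. Since $4N+2<q$, the remaining intervals have length greater than $1/(2q)$, by \eqref{separation}. There is one of them, $L$, such that $x$ is a limit of sequences $x(\theta)$ with $\theta\in L$. For $|k|\le N+1$, the interval $L+k\omega$ contains no point of $i\omega+\Z$ with $|i|\le N$. Hence
\[
|x_k(\theta)-x_k|\le T_N\qquad\text{for }\theta\in L,\ |k|\le N+1 .
\]
By (A3), there are $C,\gamma>0$, independent of $q$ and $x$, such that
\begin{equation}\label{holder}
Q_{x(\theta)}(\zeta)\le Q_x(\zeta)+CT_N^\gamma\|\zeta\|_2^2\qquad\text{for }\theta\in L .
\end{equation}

Choose an open interval $I\subset L$ of length $1/(2q)$. The arcs $I+k\omega$, $|k|\le N+1$, are disjoint in $\T$. Let $v_s=u+s\zeta_k$ on $I+k\omega+\Z$ for $|k|\le N$, and $v_s=u$ elsewhere. The first variation of the action vanishes on minimal sequences, so
\[
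\A(v_s)-\A(u)=\frac{s^2}2\int_IQ_{x(\theta)}(\zeta)\,d\theta+o(s^2).
\]
The function $u$ takes no value in $\Gamma$. By \eqref{push}, as $s\downarrow0$,
\[
\int_0^1\big(W(v_s)-W(u)\big)\,d\theta\ge s\,|I|\sum_k\zeta_k+o(s).
\]
Insert these in \eqref{key} and let $s\to0$. Using $\sum\zeta_k\ge\|\zeta\|_2$ and \eqref{holder}, we get
\[
\frac{\|\zeta\|_2^2}{4Kq}\le Q_x(\zeta)+CT_N^\gamma\|\zeta\|_2^2 .
\]
By Proposition \ref{decay}, $T_N^\gamma=o(1/q)$. The lemma follows.
\end{proof}

Passing from a window to the whole line costs only $O(q^{-2})$, by the usual localization formula. Let $\chi(k)$ be the multiple of $\max(N-|k|,0)$ for which $\sum\chi(k)^2=1$. Then
\[
\epsilon_N:=\sum_k\big(\chi(k+1)-\chi(k)\big)^2\le\frac3{N^2}.
\]
Put $\chi_j(k)=\chi(k-j)$. For any finitely supported $\zeta$, expanding the squares gives
\[
\sum_jQ_x(\chi_j\zeta)=Q_x(\zeta)+\epsilon_N\sum_kb_k\zeta_k\zeta_{k+1},\qquad\sum_j\|\chi_j\zeta\|_2^2=\|\zeta\|_2^2 .
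\]
By Lemma \ref{window},
\[
Q_x(\zeta)\ge\Big(\frac1{5Kq}-\frac{3B}{N^2}\Big)\|\zeta\|_2^2 .
\]
Since $N\sim q/5$, the constant is positive for large $q$. One such $q$ proves property (i).

The alternative in Theorem \ref{dichotomy} thus holds at every regular pair. The theorem follows from Lemma \ref{ae}, together with Fubini's theorem for its last sentence.

\subsection{Completeness for typical maps}\label{end}

\begin{proof}[Proof of Theorem \ref{typical}]
Take $V$ for which the alternative in Theorem \ref{dichotomy} holds outside a Borel null set $\Omega_0$ of irrationals. Apply Theorem \ref{all} to $h_V$. By parts (a) and (b) of that theorem, for a.e.\ $c\in Z$ the measure $\nu_c$ has a density in $L^3$ and $\rho(c)\notin\Omega_0$. For such $c$ we have $|P_c|>0$, so $M_c$ is not a cantorus of dimension zero. It is therefore a circle, which proves (b).

Let $\Omega$ be the set of irrationals for which $M_\omega$ is a cantorus. It is Borel, because it is defined by the vanishing of $\nu_\omega$ on some rational arc. We have just shown that $|\rho^{-1}(\Omega)|=0$, so Theorem \ref{all}(b) gives (a). The same theorem shows that $|\rho^{-1}(J\setminus\Q)|$ equals the total area of the circles $M_\omega$ with $\omega\in J\setminus\Q$. This is (c).
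\end{proof}

\section*{Appendix. Proof of Lemma \ref{basic}}

(i) By \eqref{wkam} and (A2), $U_c(y)-\frac B2y^2$ is a minimum of concave functions. If $x$ is a minimizer for $y$, then $U_c(x)+h(x,\cdot)+\alpha(c)$ touches $U_c$ from above at $y$. At a point of differentiability this gives $U_c'(y)=h_2(x,y)$, and by (A1) this equation determines $x$.

(ii) Since $x$ minimizes $U_c+h(\cdot,y)$,
\[
U_c(s)\ge U_c(x)+h(x,y)-h(s,y)\ge U_c(x)+p(s-x)-\tfrac B2(s-x)^2 .
\]
By (i), $U_c$ has a supergradient at $x$, and the last inequality forces it to equal $p$. Hence $U_c'(x)=p$, and (i) gives the upper bound.

(iii) Periodicity is clear. Let $y<y'$, $x=\Phi_c(y)$ and $x'=\Phi_c(y')$. If $x'<x$, then
\[
0\le\Delta_c(x,y')+\Delta_c(x',y)=\int_{x'}^x\!\int_y^{y'}h_{12}(s,t)\,dt\,ds<0,
\]
which is impossible. So $x\le x'$, and (i), (ii), (A1) and (A2) give
\[
B(x'-x)\ge U_c'(x')-U_c'(x)=h_1(x,y)-h_1(x',y')\ge b(y'-y)-B(x'-x).
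\]
Being monotone of degree one, $\Phi_c$ has a rotation number $-r$. Iterate the second inequality in \eqref{twosided}, and use that $D(x)-(c'-c)x$ is bounded. This gives $\alpha(c')-\alpha(c)\ge r(c'-c)$ for all $c'$, so $r=\alpha'(c)$.

(iv) Put $g=U_c'(x)+h_1(x,y)$. By (i) and (A2),
\[
0\le\Delta_c(x+s,y)\le\Delta_c(x,y)+gs+Bs^2 .
\]
Take $s=-g/(2B)$.

(v) By \eqref{defect} with $e=c$, we have $\Delta_c(u(\theta),u(\theta+\omega))=0$ for a.e.\ $\theta$. By continuity of $\Delta_c$, the same holds for all one-sided limits. The remaining assertions follow from (ii) and (i). \qed

\begin{thebibliography}{99}

\bibitem{AZ} M.-C. Arnaud and M. Zavidovique, \emph{Weak K.A.M. solutions and minimizing orbits of twist maps}, Trans. Amer. Math. Soc. 376 (2023).

\bibitem{AZ2} M.-C. Arnaud and M. Zavidovique, \emph{Actions of symplectic homeomorphisms/diffeomorphisms on foliations by curves in dimension 2}, Ergodic Theory Dynam. Systems 43 (2023).

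\bibitem{Au} S. Aubry, \emph{The twist map, the extended Frenkel--Kontorova model and the devil's staircase}, Physica D 7 (1983).

\bibitem{ALD} S. Aubry and P. Y. Le Daeron, \emph{The discrete Frenkel--Kontorova model and its extensions I}, Physica D 8 (1983).

\bibitem{AMB} S. Aubry, R. S. MacKay and C. Baesens, \emph{Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models}, Physica D 56 (1992).

\bibitem{BM} C. Baesens and R. S. MacKay, \emph{Cantori for multiharmonic maps}, Physica D 69 (1993).

\bibitem{Ba} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported 1 (1988).

\bibitem{CG} W. Chou and R. B. Griffiths, \emph{Ground states of one-dimensional systems using effective potentials}, Phys. Rev. B 34 (1986).

\bibitem{CFR} G. Contreras, A. Figalli and L. Rifford, \emph{Generic hyperbolicity of Aubry sets on surfaces}, Invent. Math. 200 (2015).

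\bibitem{EG} L. C. Evans and D. Gomes, \emph{Effective Hamiltonians and averaging for Hamiltonian dynamics I}, Arch. Ration. Mech. Anal. 157 (2001).

\bibitem{Go} D. Goroff, \emph{Hyperbolic sets for twist maps}, Ergodic Theory Dynam. Systems 5 (1985).

\bibitem{KZ} K. Khanin and K. Zhang, \emph{Hyperbolicity of minimizers and regularity of viscosity solutions for a random Hamilton--Jacobi equation}, Comm. Math. Phys. 355 (2017).

\bibitem{LC} P. Le Calvez, \emph{Les ensembles d'Aubry--Mather d'un diff\'eomorphisme conservatif de l'anneau d\'eviant la verticale sont en g\'en\'eral hyperboliques}, C. R. Acad. Sci. Paris 306 (1988).

\bibitem{Mk} R. S. MacKay, \emph{Hyperbolic cantori have dimension zero}, J. Phys. A 20 (1987).

\bibitem{MMP} R. S. MacKay, J. D. Meiss and I. C. Percival, \emph{Resonances in area-preserving maps}, Physica D 27 (1987).

\bibitem{Mn} R. Ma\~n\'e, \emph{Generic properties and problems of minimizing measures of Lagrangian systems}, Nonlinearity 9 (1996).

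\bibitem{M82} J. N. Mather, \emph{Existence of quasi-periodic orbits for twist homeomorphisms of the annulus}, Topology 21 (1982).

\bibitem{M84} J. N. Mather, \emph{Non-existence of invariant circles}, Ergodic Theory Dynam. Systems 4 (1984).

\bibitem{M90} J. N. Mather, \emph{Differentiability of the minimal average action as a function of the rotation number}, Bol. Soc. Brasil. Mat. 21 (1990).

\bibitem{MF} J. N. Mather and G. Forni, \emph{Action minimizing orbits in Hamiltonian systems}, Lecture Notes in Math. 1589, Springer, 1994.

\bibitem{SX} T. Shi and J. Xue, preprint on Aubry's completeness conjecture in the uniformly hyperbolic case (cited from memory; not used in the proofs).

\bibitem{TY} M. Tanzi and L.-S. Young, \emph{Existence of physical measures in some excitation-inhibition networks}, arXiv:2105.03339.

\end{thebibliography}

\end{document}
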